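# The monodromy conjecture on Gorenstein surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the monodromy conjecture for every function on every Gorenstein normal surface singularity, in its strong form: the product of the topological zeta function and the Bernstein–Sato polynomial has no poles. Némethi and Veys had proved the eigenvalue form when the link is an integral homology sphere and a semigroup condition holds. We also remove both hypotheses from their generalized monodromy conjecture, which involves differential forms. Finally, we show that on $\mathbb C^n$ the generalized conjecture, as an existence statement, is equivalent to the classical one.

## 1. Introduction

Let $(X,0)$ be a normal complex germ and $f$ a nonzero holomorphic germ with $f(0)=0$. An *eigenvalue of $f$* is a monodromy eigenvalue on the cohomology of the Milnor fibre at some point of $f^{-1}(0)$ near $0$. Let $Z(f,\omega;s)$ be the local topological zeta function of $f$ and a top-degree form $\omega$. If $X$ is Gorenstein, a generator $\omega_0$ of its canonical module is called the *standard form*.

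The generalized monodromy conjecture of Némethi and Veys [NV, §1.2] asks for a class of *allowed* forms, depending on $f$, with three properties:

1. If $\omega$ is allowed and $s_0$ is a pole of $Z(f,\omega;s)$, then $e^{2\pi i s_0}$ is an eigenvalue of $f$.
2. The standard form is allowed.
3. Every eigenvalue of $f$ arises as in (1).

Properties (1) and (2) imply the classical monodromy conjecture.

### Previous results

For smooth surfaces, Loeser [L] proved that the poles of $Z(f,\omega_0;s)$ are roots of the Bernstein–Sato polynomial. Blanco [B] completed the statement with multiplicities, and Tan [Ta] treated tuples of functions. Némethi and Veys proved (1)–(3), and Cauwbergs [C] gave a motivic version. For recent progress in higher dimension, see [E, BSZ].

For singular surfaces, the zeta function was introduced in [V1], and the best results were the following.

* Rodrigues [R, Theorem 3.2] showed that poles $s_0\le 0$ give eigenvalues if all log discrepancies are integers. This fails for positive poles [R, Example 3.5].
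* Némethi and Veys [NV] proved (1) when the link is an integral homology sphere. They proved (2) and (3) when, in addition, $(X,f)$ satisfies a semigroup condition. They work with Weil divisors, which need not be divisors of forms.
* Fonteyne and Veys [FV] showed that the conjecture fails, already on the $A_1$ singularity, if $\omega_0$ is replaced by $d\ell_1\wedge d\ell_2$ for generic linear functions $\ell_1,\ell_2$.

Némethi and Veys raised the possibility that the existence of both $f$ and $\omega_0$ on one analytic germ rules out the numerical counterexamples. They called this problem "hopeless with the present tools of the theory" [NV, §1.3]. We settle it.

### New results

The notation is recalled in §2. The polynomial $b_{f,\omega}$ is the Bernstein–Sato polynomial of $\omega f^s$. It is the usual $b_f$ when $X$ is smooth and $\omega=\omega_0$.

**Theorem A.** *Let $X$ be a Gorenstein normal surface germ and $\omega=\omega_0$. More generally, let $X$ be any normal surface germ and $\omega$ a meromorphic $2$-form with no zeros or poles outside $f^{-1}(0)$. Put $b=b_{f,\omega}$.*

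*(a) On the minimal good resolution, $b(-\nu_i/N_i)=0$ whenever $E_i$ is a component of the strict transform or an exceptional curve with $\chi(E_i^\circ)<0$.*

*(b) The product $b(s)Z(f,\omega;s)$ is a polynomial.*

*(c) The naive motivic zeta function can be written using only denominators $1-\mathbb L^{-\nu}T^N$ with $b(-\nu/N)=0$.*

*In particular, $e^{2\pi i s_0}$ is an eigenvalue of $f$ for every pole $s_0$ of either zeta function.*

There is no condition on the link or on $f$. By Rodrigues's example, "Gorenstein" cannot be weakened to "numerically Gorenstein". Corollary 7 gives versions for tuples of functions and for $\mathbb Q$-Gorenstein germs, which include all rational singularities.

**Theorem B.** *For every normal surface germ $X$ and every $f$, the holomorphic forms allowed by Definition 9 satisfy (1) and (3). If $X$ is Gorenstein, they also satisfy (2).*

Definition 9 is a numerical condition on the resolution graph. It relaxes the condition of [NV], so Theorem B does not conflict with their examples showing that their own class needs a semigroup hypothesis.

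**Theorem C.** *Let $X$ be a normal germ of dimension $n\ge2$ with $X\setminus f^{-1}(0)$ smooth. For every root of unity $\lambda$ there is a holomorphic $n$-form $\omega$ on $X_{\rm reg}$ such that $Z(f,\omega;s)$ has a pole $s_0$ with $e^{2\pi i s_0}=\lambda$, and all its other poles are integers.*

Since $1$ is always an eigenvalue, finitely many forms achieve (1) and (3) in every dimension. Thus for $f$ on $\mathbb C^n$, a class satisfying (1)–(3) exists if and only if the classical conjecture holds for $f$. Veys [V2] realized eigenvalues by poles without controlling the other poles, and expected this existence statement to be "a lot stronger" than the classical conjecture [V2, 0.7].

### Method

As in [L], we study a multivalued residue form on each exceptional curve. On a smooth surface, Loeser's bound $\alpha_j\le1$ says that this form has no zeros. Its non-exactness then follows from an argument of Deligne and Mostow [DM]; see also Esterov's study of its antiderivatives [E].

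On singular surfaces the bound fails, and the numerical data no longer prevent the residue from being exact. The new step is to differentiate the functional equation with respect to $s$. This fixes the constants of integration and forces the primitive to vanish at the zeros of the residue. The primitive divided by the residue is then a logarithmic vector field.

## 2. Preliminaries

Except in §5, $X$ is a small representative of a normal surface germ and $U=X\setminus f^{-1}(0)$. The form $\omega\neq0$ is meromorphic on $X$ and holomorphic on $U$. We call it a *volume form* if it has no zeros on $U$.

### Resolutions

A *good resolution* $\pi:Y\to X$ is a resolution that is an isomorphism over $X\setminus\{0\}$ and for which the preimage of $f^{-1}(0)\cup\operatorname{div}\omega$ has simple normal crossings. It is *minimal* if no blow-down of it is good. On $Y$, write
$$\operatorname{div}f=\sum N_iE_i,\qquad \operatorname{div}\omega=\sum(\nu_i-1)E_i .$$
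There are three kinds of curves $E_i$:

* *exceptional curves*, which are compact;
* *branches*, the strict transforms of the components of $f^{-1}(0)$;
* *zero curves*, the remaining ones, which have $N_i=0$ and $\nu_i\ge2$.

The dual graph $\Gamma$ of all these curves is connected and contains a branch. Let $\delta_v$ be the valency of $v$, and let $E_v^\circ$ be $E_v$ minus the other curves. Neighbours $j\sim v$ are counted once for each intersection point. Then
$$Z(f,\omega;s)=\sum_{v\text{ exceptional}}\frac{\chi(E_v^\circ)}{\nu_v+sN_v}+\sum_{\text{edges }ij}\frac1{(\nu_i+sN_i)(\nu_j+sN_j)}.$$
If $\Gamma$ is a single branch, the zeta function is instead $1/(\nu+sN)$.

For exceptional $E_v$ with $\kappa=-E_v^2$, the equality $\operatorname{div}f\cdot E_v=0$ and adjunction give
$$\kappa N_v=\sum_{j\sim v}N_j,\qquad \kappa\nu_v=\sum_{j\sim v}\nu_j+\chi(E_v^\circ).\tag{2.1}$$
Given $s_0\in\mathbb Q$, put $\alpha_i=\nu_i+s_0N_i$. If $\alpha_v=0$, then
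$$\sum_{j\sim v}\alpha_j=-\chi(E_v^\circ).\tag{2.2}$$

The following cancellation is well known.

**Lemma 1.** *Suppose that every $E_v$ with $\alpha_v=0$ is exceptional and rational, has no neighbour with $\alpha_j=0$, and has at most two neighbours with $\alpha_j\ne1$. Then $s_0$ is not a pole of $Z(f,\omega;s)$.*

*Proof.* The pole is at most simple, and $E_v$ contributes $N_v^{-1}\bigl(2+\sum_{j\sim v}(\alpha_j^{-1}-1)\bigr)$ to the residue. By (2.2), $\sum(\alpha_j-1)=-2$. After deleting or inserting entries equal to $1$, the list of the $\alpha_j$ is therefore $(a,-a)$. So the contribution vanishes. ∎

### The Bernstein–Sato polynomial

Embed $X$ in $M=(\mathbb C^m,0)$. Let $\mathcal B$ be the direct image on $M$ of the right $\mathcal D_Y$-module $\Omega^2_Y[1/f]$. Inverting $f$ kills coherent sheaves supported at $0$, so the relative de Rham complex gives
$$\mathcal B=\operatorname{coker}\bigl(d:\Omega^1_X[1/f]\otimes_{\mathcal O_M}\mathcal D_M\to\Omega^2_X[1/f]\otimes_{\mathcal O_M}\mathcal D_M\bigr).$$
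Here the tensor products are sheaves of differential operators from $\mathcal O_M$ to forms, and $d$ acts by composition. The module $\mathcal B$ is regular holonomic, and $\omega\otimes1$ is a section of it.

Define $b_{f,\omega}$ as the monic polynomial $b$ of least degree with $b(s)\,\omega f^s\in(\omega f^{s+1})\mathcal D_{M,0}[s]$. It exists by [K1]. For Bernstein–Sato polynomials on singular spaces, compare [To, DP].

Explicitly, the functional equation says that there are $P\in\mathcal D_{M,0}[s]$ and a finite sum $B=\sum_\gamma\theta_\gamma(s)\,\partial^\gamma$, with $\theta_\gamma\in\Omega^1_{X,0}[1/f][s]$, such that
$$b(s)\,\varphi f^s\omega-(P\varphi)f^{s+1}\omega=d(f^sB\varphi)\tag{2.3}$$
on $U$, for all local holomorphic functions $\varphi$ on $M$.

We use the theorem of Malgrange and Kashiwara [M, K2]: the roots of the Bernstein–Sato polynomial of a section of a regular holonomic module exponentiate to monodromy eigenvalues on the nearby cycles of its de Rham complex. Off $f=0$, the de Rham complex of $\mathcal B$ is $\mathbb C_U[2]$. Hence
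$$b_{f,\omega}(s_0)=0\ \Longrightarrow\ e^{2\pi i s_0}\text{ is an eigenvalue of }f.\tag{2.4}$$
Sign conventions do not matter, since the set of eigenvalues is stable under inversion.

## 3. Residues of the functional equation

Fix a good resolution, an identity (2.3), and $s_0\in\mathbb Q$. Put $\Omega=f^{s_0}\omega$. All multivalued objects below use the same local determination of $f^{s_0}$, so they have the same monodromy.

Set $\beta(s)=B1$, $\beta_0=f^{s_0}\beta(s_0)$ and $\beta_1=f^{s_0}\beta'(s_0)$. Take $\varphi=1$ in (2.3), multiply by $f^{s_0-s}$, and expand to first order in $s-s_0$. We obtain holomorphic functions $h_0,h_1$ on $X$ with
$$d\beta_0=(b(s_0)+fh_0)\,\Omega,\tag{3.1}$$
$$d\beta_1+\frac{df}f\wedge\beta_0=(b'(s_0)+fh_1)\,\Omega.\tag{3.2}$$

Suppose $N_i>0$ and $\alpha_i\in\mathbb Z_{\ge0}$. Near a point of $E_i^\circ$, take coordinates with $E_i=\{x=0\}$. The forms above are meromorphic there, and $\Omega=\frac{dx}x\wedge\tilde\eta$ with $\tilde\eta$ holomorphic. The Poincaré residue $\eta_i=\tilde\eta|_{E_i}$ is zero if $\alpha_i>0$. It has no zeros on $E_i^\circ$ if $\alpha_i=0$. Expand
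$$\beta_0=\sum_kx^k\Bigl(A_k(y)\frac{dx}x+G_k(y)\,dy\Bigr),\qquad\text{and put } R_i=A_0 .$$

The function $R_i$ is independent of the coordinates. Indeed, (3.1) gives $kG_k=A_k'$ for $k<0$. So for $g=\sum_{k<0}x^kA_k/k$, the form $\beta_0-dg$ is logarithmic with residue $R_i$. Any other meromorphic $g$ making $\beta_0-dg$ logarithmic differs from this one by a holomorphic function.

Thus $R_i$ is a multivalued holomorphic function on $E_i^\circ$. The term $k=0$ of (3.1) gives
$$dR_i=-b(s_0)\,\eta_i.\tag{3.3}$$

At $p\in E_i\cap E_j$, choose coordinates with $E_j=\{y=0\}$ and $f=x^{N_i}y^{N_j}$. Then, with $u$ a unit,
$$\Omega=u\,x^{\alpha_i}y^{\alpha_j}\,\frac{dx}x\wedge\frac{dy}y,\qquad R_i\in y^{\alpha_j}\,\mathbb C\{y\}[y^{-1}].\tag{3.4}$$
In particular, a locally constant $R_i$ is zero if some neighbour has $\alpha_j\notin\mathbb Z$.

**Lemma 2.** *If $E_a$ is a branch with $\alpha_a\in\mathbb Z_{\ge0}$, then $R_a=0$. If $\alpha_a=0$, then also $b(s_0)=0$.*

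*Proof.* Near a general point of $E_a$, choose coordinates $(x,y,z_3,\dots,z_m)$ on $M$ with $X=\{z=0\}$ and $E_a=\{x=z=0\}$. Let $r(\varphi)$ be the coefficient of $x^0\,dx/x$ in $f^{s_0}B(s_0)\varphi$. This is a differential operator:
$$r(\varphi)=\sum_\gamma c_\gamma(y)\,(\partial^\gamma\varphi)|_{E_a},$$
with finitely many terms. The computation giving (3.3), applied to (2.3) at $s=s_0$, yields
$$d\,r(\varphi)=-b(s_0)\,\varphi|_{E_a}\,\eta_a .$$
The right side involves no derivatives of $\varphi$. If $r\ne0$, then $\partial_y\circ r$ has order $\operatorname{ord}r+1\ge1$, a contradiction. Hence $r=0$. This gives $R_a=r(1)=0$ and $b(s_0)\eta_a=0$. ∎

**Lemma 3.** *Let $p\in E_i\cap E_j$ with $N_i,N_j>0$ and $\alpha_i,\alpha_j\in\mathbb Z_{\ge0}$. Then $R_i$ and $R_j$ are holomorphic at $p$, and*
$$\frac{R_j(p)}{N_j}-\frac{R_i(p)}{N_i}=\frac{b'(s_0)}{N_iN_j}\operatorname{res}_p\eta_i .$$
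*The residue on the right is nonzero exactly when $\alpha_i=\alpha_j=0$.*

*Proof.* By (3.3) and (3.4), $R_i$ is meromorphic at $p$ and $dR_i$ has at most a simple pole. So $R_i$ is holomorphic, and likewise $R_j$.

In the coordinates of (3.4), write $\beta_0=A\frac{dx}x+G\frac{dy}y$. The Laurent series $A$ and $G$ have constant terms $R_i(p)$ and $R_j(p)$. Compare the coefficients of $x^0y^0\frac{dx}x\wedge\frac{dy}y$ in (3.2). The forms $d\beta_1$ and $fh_1\Omega$ contribute $0$. The form $\frac{df}f\wedge\beta_0$ contributes $N_iR_j(p)-N_jR_i(p)$, and $\Omega$ contributes $\operatorname{res}_p\eta_i$. The last assertion follows from (3.4). ∎

**Lemma 4.** *Suppose $b(s_0)\neq0$, and let $E_v$ be exceptional with $\alpha_v=0$. Then no neighbour has $\alpha_j=0$, and $\xi=R_v/\eta_v$ is a nonzero single-valued holomorphic vector field on $E_v^\circ$.*

*At $p\in E_v\cap E_j$, the field $\xi$ has a simple zero, unless $\alpha_j\in\mathbb Z_{>0}$ and $R_v(p)\ne0$. In that case it has order $1-\alpha_j$. If $\eta_v$ is single-valued, the same holds after adding a constant to $R_v$.*

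*Proof.* By (3.3), $R_v$ is nonconstant, and it has the same monodromy as $\eta_v$. Near $p$, both $\eta_v$ and $dR_v$ are units times $y^{\alpha_j-1}dy$. The differential of a meromorphic function has no residue, so $\alpha_j\ne0$.

Integrating termwise, $R_v$ is a constant plus a unit times $y^{\alpha_j}$. By (3.4), the constant is zero if $\alpha_j\notin\mathbb Z$. It does not affect the order if $\alpha_j<0$. Dividing by $\eta_v$ gives the stated orders. ∎

## 4. Proof of Theorem A

In this section $\omega$ is a volume form and $\pi$ is minimal. There are no zero curves.

**Lemma 5.** *There is no nonempty connected set $\Pi$ of exceptional curves such that $\alpha_i\ge1$ on $\Pi$ and $\alpha_k\le0$ for all other curves $E_k$ meeting $\Pi$.*

*Proof.* Suppose $\Pi$ exists. We first show that it contracts to a smooth point. Let $Y'$ be a smooth surface obtained from $Y$ by blowing down a proper, possibly empty, subset of $\Pi$. Let $\Pi'$ consist of the images of the remaining curves of $\Pi$. On compact curves, $K_{Y'}$ is numerically equal to
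$$\operatorname{div}\omega+s_0\operatorname{div}f=\sum(\alpha_i-1)E_i .$$
The other curves meeting $\Pi'$ have coefficient at most $-1$ in this sum. There is at least one such curve, since $\Gamma$ is connected and contains a branch.

Put $D=\sum_{i\in\Pi'}(\alpha_i-1)E_i\ge0$. If $D\ne0$, negative definiteness gives $i\in\Pi'$ with $D\cdot E_i<0$. If $D=0$, choose $i\in\Pi'$ meeting a curve outside $\Pi'$. In both cases $K_{Y'}\cdot E_i<0$ and $E_i^2<0$, so $E_i$ is a $(-1)$-curve. By induction, all of $\Pi$ contracts to a smooth point $q$.

The last curve contracted is the exceptional curve of the blow-up of $q$. Its value of $\alpha$ satisfies
$$1\le\alpha=2+\sum_k(\alpha_k-1)\operatorname{mult}_qE_k\le2-\sum_k\operatorname{mult}_qE_k .$$
So the remaining divisor is smooth at $q$. The blown-down surface is therefore a good resolution, contradicting minimality. ∎

**Lemma 6.** *If $\alpha_i\in\mathbb Z_{>0}$, then $R_i=0$. If moreover $p\in E_i\cap E_v$ and $\alpha_v=0$, then $R_v(p)=0$.*

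*Proof.* Let $\Pi$ be the connected component of $\{j:\alpha_j\in\mathbb Z_{>0}\}$ containing $i$. For $j\in\Pi$, the function $R_j$ is locally constant by (3.3). By Lemma 3, if one of these functions vanishes, all do.

By Lemma 5, either $\Pi$ contains a branch or it meets a curve with $\alpha_k\notin\mathbb Z$. So some $R_j$ vanishes, by Lemma 2 or by (3.4) respectively. The second assertion follows from Lemma 3. ∎

**Proof of (a).** Branches are covered by Lemma 2. Let $E_v$ be exceptional, put $s_0=-\nu_v/N_v$, and suppose $b(s_0)\ne0$. By Lemmas 4 and 6, $\xi$ is a nonzero holomorphic vector field on $E_v$ that vanishes at all $\delta_v$ intersection points. Hence $\delta_v\le2-2g(E_v)$, that is, $\chi(E_v^\circ)\ge0$.

**Proof of (b).** Suppose first that $b(s_0)\ne0$. By (a), every curve with $\alpha_v=0$ is exceptional with $\chi(E_v^\circ)\ge0$. Since $\delta_v\ge1$, it is rational with $\delta_v\le2$. Lemmas 4 and 1 show that $s_0$ is not a pole.

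It remains to show that a double pole $s_0$ satisfies $b'(s_0)=0$. We already know $b(s_0)=0$, so all the functions $R_i$ are locally constant. Call a curve $E_k$ with $\alpha_k=0$ an *end* if it is a branch or $\chi(E_k^\circ)<0$.

We claim that $R_k=0$ for every end. For a branch this is Lemma 2. Otherwise (2.2) gives a neighbour with $\alpha_j>0$. We then apply Lemma 6 if $\alpha_j\in\mathbb Z$, and (3.4) if not.

Since the pole is double, two curves with $\alpha=0$ meet. If one of them is not an end, (2.2) shows that it is rational of valency two and that both its neighbours have $\alpha=0$. Such curves cannot form a closed cycle by themselves, because $\Gamma$ is connected and contains a branch. Extending in both directions, we obtain a path $E_{i_0},\dots,E_{i_l}$ of curves with $\alpha=0$, where $l\ge1$. Its first and last curves are ends, possibly equal, and its inner curves are rational of valency two.

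Let $p_t\in E_{i_{t-1}}\cap E_{i_t}$ be the successive intersection points, and continue one determination of $\Omega$ along the path. By (3.4), the two residue forms at $p_t$ have opposite residues. By the residue theorem, the two residues on an inner curve are also opposite. Therefore $c=\operatorname{res}_{p_t}\eta_{i_{t-1}}\neq0$ does not depend on $t$. Summing Lemma 3 along the path gives
$$0=\frac{R_{i_l}}{N_{i_l}}-\frac{R_{i_0}}{N_{i_0}}=b'(s_0)\,c\sum_{t=1}^l\frac1{N_{i_{t-1}}N_{i_t}} .$$
Hence $b'(s_0)=0$.

**Proof of (c).** The case of a single branch is clear. Otherwise, with $x_i=\mathbb L^{\nu_i}T^{-N_i}$, the motivic zeta function is, up to a power of $\mathbb L$,
$$\sum_{v\text{ exceptional}}[E_v^\circ]\frac{\mathbb L-1}{x_v-1}+\sum_{\text{edges }ij}\frac{(\mathbb L-1)^2}{(x_i-1)(x_j-1)} .$$
We use the standard summation over chains. Let $E_1,\dots,E_r$ be a maximal chain of rational exceptional curves of valency at most two, lying between $E_0$ and $E_{r+1}$. If $E_r$ has valency one, put $x_{r+1}=\mathbb L$.

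Choose a basis $e_0,e_1$ of $\mathbb Z^2$ and define $e_2,\dots,e_{r+1}$ by $e_{i-1}+e_{i+1}=-E_i^2\,e_i$. By negative definiteness, these vectors give a regular subdivision of a strictly convex cone. By (2.1), $e_i\mapsto x_i^{-1}$ extends to a character of $\mathbb Z^2$.

The terms involving the chain add up to $(\mathbb L-1)^2$ times the generating function of the interior lattice points of this cone. That function has denominator $(1-x_0^{-1})(1-x_{r+1}^{-1})$, and a factor $1-\mathbb L^{-1}$ cancels against $\mathbb L-1$. Only denominators belonging to the curves in (a) remain.

The last assertion of Theorem A follows from (2.4). ∎

**Example.** In Rodrigues's example, reproduced in [NV, §7.4], $s_0=1/3$ is a pole but $e^{2\pi i/3}$ is not an eigenvalue. The rational curve responsible has three neighbours, with $\alpha_j=1/3,\,-1,\,5/3$. If both $f$ and $\omega_0$ existed, its residue form would be a nonzero multiple of $y^{-2/3}(y-1)^{-2}dy$. This has a nonzero residue at $y=1$, contradicting (2.4) and (3.3). So no Gorenstein germ with that graph carries a function with those multiplicities.

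**Corollary 7.**

*(i) Let $\omega$ be a volume form for $f=f_1\cdots f_r$, where $f_k(0)=0$, and write $F^{\mathbf s}=\prod f_k^{s_k}$. Define $Z(\mathbf s)$ by replacing $sN_i$ with $\sum_ks_k\operatorname{ord}_{E_i}f_k$. If $b(\mathbf s)\,\omega F^{\mathbf s}\in(\omega fF^{\mathbf s})\mathcal D_{M,0}[\mathbf s]$, then $b(\mathbf s)Z(\mathbf s)$ is a polynomial.*

*(ii) Let $X$ be $\mathbb Q$-Gorenstein, with index-one cover $\rho:X'\to X$ and standard form $\omega'$ on $X'$. Define $Z(f;s)$ on $X$ by taking the $\nu_i$ to be the log discrepancies. Then $b_{f\circ\rho,\omega'}(s)Z(f;s)$ is a polynomial. In particular, every pole gives an eigenvalue of $f\circ\rho$.*

*Proof.* The proof of Theorem A(b) used neither the minimality of $b$ nor the integrality of the $\nu_i$. It applies unchanged when $\omega$ is a multivalued root of a pluricanonical form with no zeros or poles on $U$, provided $P1$ is single-valued and $B1$ has the same monodromy as $\omega$.

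For (i), restrict to a line $\mathbf s=\mathbf c+s(1,\dots,1)$ with $\mathbf c\in\mathbb Q^r$, and apply this observation to $F^{\mathbf c}\omega$. Thus $bZ$ has no pole on any such line. These lines are dense and transverse to every candidate polar hyperplane, so $bZ$ is a polynomial.

For (ii), choose $\omega'$ to be an eigenvector of the cyclic covering group, and embed $X'$ equivariantly. After averaging (2.3) over the group, $P1$ is invariant and $B1$ has the same character as $\omega'$. So (3.1) and (3.2) descend to $X$, with $\omega'$ viewed as a multivalued form. Lemma 2 also descends, because its proof is local at a point where $\rho$ is étale. ∎

## 5. Prescribing poles

Let $X$ and $f$ be as in Theorem C. Consider a resolution $\pi:Y\to X$ that is an isomorphism off $f^{-1}(0)$ and has the following properties:

* $\operatorname{div}f=\sum N_iE_i$ has simple normal crossings;
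* $\pi^{-1}(0)$ is a union of components $E_i$;
* there is a divisor $A=\sum a_iE_i\ge0$ with $-A$ relatively ample.

Such resolutions are obtained by blowing up centres over $f^{-1}(0)$, starting with the origin. For surfaces, the last property is automatic by negative definiteness.

**Proposition 8.** *Let $E_0$ be a compact component, or any component if $n=2$. Suppose $\lambda^{N_0}=1$. There is a holomorphic $n$-form $\omega$ on $X_{\rm reg}$, also resolved by $\pi$, such that:*

* *$N_i$ divides $\nu_i$ for all components $E_i\neq E_0$ of $\operatorname{div}f$;*
* *$s_0=-\nu_0/N_0$ is a pole of $Z(f,\omega;s)$, and $e^{2\pi i s_0}=\lambda$.*

*Proof.* Choose positive integers $\nu_i^*$ such that $N_i\mid\nu_i^*$ for $i\neq0$, $\exp(-2\pi i\nu_0^*/N_0)=\lambda$, and the ratios $\nu_i^*/N_i$ are distinct. Replace $A$ by a multiple so that $N_i\mid a_i$ for all $i$. Put $\nu_i=\nu_i^*+ka_i$.

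For $k\gg0$, the line bundle $\Omega^n_Y\bigl(-\sum(\nu_i-1)E_i\bigr)$ is generated by finitely many sections near $\pi^{-1}(0)$. By Bertini's theorem, a general linear combination is a holomorphic form $\omega$ with divisor $\sum(\nu_i-1)E_i+H$, where $H$ is smooth and transverse to all strata $E_I^\circ$ of $\operatorname{div}f$. This form descends to $X_{\rm reg}$. Since $H$ has $(N,\nu)=(0,2)$,
$$Z(f,\omega;s)=\sum_I\Bigl(\chi(E_I^\circ)-\tfrac12\chi(E_I^\circ\cap H)\Bigr)\prod_{i\in I}\frac1{\nu_i+sN_i},$$
where $I$ runs over the sets containing a compact component.

For $i\ne0$, the number $\alpha_i=\nu_i+s_0N_i\in N_0^{-1}\mathbb Z$ is an affine function of $k$ that is nonzero at $k=0$. Hence $|\alpha_i|\ge1/N_0$ for large $k$, and
$$N_0\operatorname{res}_{s_0}Z=\sum_{I\ni0}\Bigl(\chi(E_I^\circ)-\tfrac12\chi(E_I^\circ\cap H)\Bigr)\prod_{i\in I\setminus\{0\}}\alpha_i^{-1}.$$
If $n=2$ and $E_0$ is a branch, this is a single nonzero term.

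Now let $E_0$ be compact. For a compact closed stratum $V$ of dimension $d\ge1$, adjunction gives
$$\chi(V\cap H)=\int_Vc(T_V)\frac{H}{1+H}=(-1)^{d-1}\bigl((-A)^d\cdot V\bigr)k^d+O(k^{d-1}).$$
By inclusion–exclusion,
$$N_0\operatorname{res}_{s_0}Z=\tfrac12(-1)^{n-1}\bigl((-A)^{n-1}\cdot E_0\bigr)k^{n-1}+O(k^{n-2}).$$
By ampleness this is nonzero for large $k$. ∎

**Proof of Theorem C.** Take a compact component $E$, of multiplicity $N$. Blow up a general point of $E$. Then repeatedly blow up a general point of the intersection of the newest divisor with the strict transform of $E$. The new divisors have multiplicities $N,2N,3N,\dots$, so one of them, $E_0$, satisfies $\lambda^{N_0}=1$. Apply Proposition 8. All candidate poles other than $s_0$ are integers. ∎

## 6. Allowed forms on normal surfaces

Let $E_v$ be an exceptional curve of a good resolution. Put $s_v=-\nu_v/N_v$ and $\alpha_i^v=\nu_i+s_vN_i$.

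A *tail* at $v$ is a connected component of $\Gamma\setminus\{v\}$ that is a tree, is joined to $v$ by exactly one edge, and consists of rational exceptional curves and zero curves. Its *slope* is $\alpha_j^v$, where $j$ is its vertex adjacent to $v$. It is *integral* if $\alpha_i^v\in\mathbb Z$ for all its vertices.

**Definition 9.** An exceptional vertex $v$ is *critical* if $E_v$ is rational, there are at least $\delta_v-2$ integral tails at $v$, and some integral tail has slope at least $2$. A nonzero holomorphic $2$-form on $X\setminus\{0\}$ is *allowed* if, on some good resolution, every critical vertex with $s_v\notin\mathbb Z$ has at least $\delta_v-2$ tails of slope $1$.

For integral homology sphere links, the slopes are the numbers $i_\ell/d_\ell$ of [NV, §4.1]. So every holomorphic form allowed there is allowed here.

The multiplicities of $f$ enter only through the exemption for $s_v\in\mathbb Z$. Without this exemption one gets a smaller class that depends only on $f^{-1}(0)$, as in [NV]. The proof below gives (1) and (2) for that class too. We do not claim (3) for it.

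For a root of unity $\lambda$, a *$\lambda$-cluster* is a connected component of the subgraph $\{i:\lambda^{N_i}=1\}$ that contains an exceptional vertex. A cluster is *thin* if it is a tree, its exceptional curves are rational, and exactly two edges leave it, both from the same vertex. The next lemma is a familiar consequence of A'Campo's formula; compare [R].

**Lemma 10.** *Suppose that $\pi$ is not an isomorphism and that $\lambda^{N_a}\neq1$ for every branch $E_a$. Then every $\lambda$-cluster has a vertex from which at least two edges leave the cluster. Moreover, $\lambda$ is an eigenvalue of $f$ if and only if some $\lambda$-cluster is not thin.*

*Proof.* Zero curves are leaves attached to exceptional vertices and do not affect the statement, so we delete them. A cluster $S$ contains no branch, so some edge leaves it. By the first relation in (2.1), no vertex of $S$ has exactly one outgoing edge. Thus the number $e(S)$ of outgoing edges is at least $2$.

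The eigenvalues at a general point of a branch are the $N_a$-th roots of unity. The number of components of the Milnor fibre $F_0$ at $0$ divides every $N_a$. Hence $\lambda$ can occur only on $H^1(F_0)$. By A'Campo's formula [AC], its multiplicity there is
$$\sum_S\sum_{v\in S}\bigl(2g(E_v)-2+\delta_v\bigr)=\sum_S\Bigl(2\sum_{v\in S}g(E_v)+2b_1(S)+e(S)-2\Bigr),$$
where $b_1(S)$ is the first Betti number of the graph $S$. Each summand on the right is nonnegative, and it vanishes exactly when $S$ is thin. ∎

**Proof of Theorem B.**

*Property (1).* Let $\omega$ be allowed, and work on a resolution as in Definition 9. Let $s_0\in\mathbb Q$ be such that $\lambda=e^{2\pi is_0}$ is not an eigenvalue. Then $s_0\notin\mathbb Z$, every branch has $\alpha_a\notin\mathbb Z$, and $b_{f,\omega}(s_0)\ne0$ by (2.4).

Let $\alpha_v=0$. Then $E_v$ is exceptional, and by Lemma 4 no neighbour has $\alpha_j=0$. By Lemma 10, $v$ lies in a thin cluster, so $E_v$ is rational. By Lemma 1, it suffices to show that at most two neighbours have $\alpha_j\ne1$. If $v$ is critical, this follows from Definition 9. Assume that $v$ is not critical.

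Let $c$ be the vertex from which the two edges leave the cluster. There are two cases.

* If $v=c$, two neighbours have $\alpha_j\notin\mathbb Z$, and all other edges lead to integral tails.
* If $v\ne c$, all neighbours have $\alpha_j\in\mathbb Z$, and all edges except the one towards $c$ lead to integral tails.

In either case there are at least $\delta_v-2$ integral tails. Since $v$ is not critical, they all have slope at most $1$.

In the first case, no neighbour has $\alpha_j\in\mathbb Z_{\ge2}$. In the second, at most one does, and $\eta_v$ is single-valued on $E_v\cong\mathbb P^1$. If there is such a neighbour, add a constant to $R_v$ so that it vanishes at that intersection point.

By Lemma 4, $\xi$ is now a nonzero holomorphic vector field on $\mathbb P^1$ that vanishes at every intersection point with $\alpha_j\ne1$. There are at most two such points.

*Property (2).* Take the minimal good resolution for $(f,\omega_0)$. Suppose an integral tail at $v$ has positive slope. The connected component of $\{i:\alpha_i^v>0\}$ containing the first vertex of the tail lies inside the tail, because $\alpha_v^v=0$. This component contradicts Lemma 5 for $s_0=s_v$. So there are no critical vertices, and $\omega_0$ is allowed.

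*Property (3).* Let $\lambda$ be an eigenvalue, and fix a resolution of $f$ as in §5. If $\lambda^{N_a}=1$ for some branch, let $E_0$ be that branch. Otherwise Lemma 10 gives a cluster $S$ that is not thin. In that case let $E_0$ be a vertex of $S$ with at least two outgoing edges.

Apply Proposition 8. We get a holomorphic form whose zeta function has a pole inducing $\lambda$, and for which $s_v\in\mathbb Z$ at every exceptional vertex other than $E_0$. The graph changes only by the addition of zero curves.

If $E_0$ is exceptional, it is not critical. Otherwise it would be rational, and all its edges except two outgoing ones would lead to integral tails, making $S$ thin. Hence the form is allowed. ∎
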